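# Beyond the Razumov–Stroganov correspondence: a crossing sum rule and Cardy's formula for fully packed loops

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Cardy's formula for uniformly random fully packed loops on the honeycomb lattice, or equivalently for the ground states of the triangular Ising antiferromagnet. It holds in every Jordan domain, with boundary conditions of Temperleyan type. The proof rests on an exact sum rule, which expresses a finite-size crossing probability through a row sum of the inverse Kasteleyn matrix. On the square lattice, the same argument writes the number of fully packed loop configurations with a crossing as a sum of six-vertex partition functions.

## 1. Introduction

A fully packed loop (FPL) configuration is a set of edges of a lattice that covers every vertex exactly twice. Razumov and Stroganov [1] conjectured that on a square grid with domain wall boundary conditions, the pairing of the boundary by the paths has the same law as in the O(1) loop model on a half-infinite cylinder, that is, as in critical bond percolation. Di Francesco and Zinn-Justin [2] proved the corresponding sum rule, and Cantini and Sportiello [3] proved the conjecture. The correspondence concerns a special geometry. It leaves open whether fully packed loops connect the boundary of a general planar domain as percolation interfaces do.

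For percolation the basic answer is Cardy's formula [4] for the probability of crossing a domain with four marked points. Smirnov [5] proved it for sites of the triangular lattice, and recent preprints treat bonds of the square lattice and Voronoi percolation [6].

Much less is known about fully packed loops. On the honeycomb lattice they are the complements of dimer coverings, and they form the point n = 1, x = ∞ of the loop O(n) model. Transfer matrix, Bethe Ansatz and Coulomb gas computations predict that they have the dimension 7/4 of percolation hulls [7, 8, 9]. The model lacks positive association, however, and the Gaussian limit of the dimer height function does not describe the loops, which record the parity of the height. The strongest rigorous result we know is that of Glazman and Rey [10]: in the plane there are either infinitely many loops around every face or a unique bi-infinite path. They raise crossing estimates as the next problem, and record CLE₄, rather than the CLE₆ of percolation, as the expected limit.

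In this paper we prove that the crossing probabilities of the honeycomb FPL model converge to Cardy's formula in every Jordan domain (Theorem 2). They are therefore conformally invariant and equal to those of percolation. Some restriction on the boundary is unavoidable, since a dimer boundary can freeze the interior. Ours is a three-arc version of the Temperleyan condition [11], under which Kenyon proved conformal invariance for domino heights [12]. As in [2], the key step identifies a loop quantity with a determinant (Theorem 1). It uses no a priori crossing estimate.

Several ingredients have precedents. Lemma 4 is the topological fact behind the proof of Cardy's formula by Khristoforov and Smirnov [13]. They combine it with the independence of the colours, and we combine it with a dimer move. That move was suggested by the lattice conservation laws attached to quantum groups [14, 15]. The linear equation we reach is the triangle equation of Dynnikov and Novikov [16], and its limit is Smirnov's harmonic triple [5].

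Section 2 introduces the domains and the dimer determinant. Section 3 defines the loop model and proves the sum rule and Cardy's formula. Section 4 gives the sum rule for the square lattice, and Section 5 says what remains open. Appendix A contains small examples.

## 2. Dimers on step polygons

Let τ = e^{2πi/3} and 𝕋 = ℤ + τℤ. The translates of the triangle {0, 1, 1+τ} are *up triangles*, and the other faces of 𝕋 are *down triangles*. The *type* of a lattice point is

$$c(m+n\tau)=-m-n \pmod 3 .$$

It drops by one along each of the vectors 1, τ, τ². Going counterclockwise, the types therefore decrease around an up triangle and increase around a down triangle. Types and their indices are always taken mod 3.

A *step polygon* P is the closed region bounded by a simple counterclockwise lattice polygon made of straight *steps* in the directions 1, τ, τ². Three steps have length 2 and are called *short*. All others have length 3 and are called *long*. Consecutive steps may be collinear. The endpoints of the steps are the *posts*. Every boundary edge belongs to an up triangle of P.

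On each short step we mark one point that is not a lattice point. A long step preserves the type of the posts, and a short step raises it by one. We can thus name the marked points a₀, a₁, a₂, counterclockwise, so that

$$\text{the posts on the arc } A_j=(a_{j+1},a_{j+2}) \text{ have type } j. \tag{2.1}$$

The other lattice points of A_j have type j+1 or j+2.

Put a white vertex at each lattice point of P and a black vertex at the centre of each up triangle of P. Joining each black vertex to its three corners gives a piece Γ of the honeycomb lattice. Let G be Γ with the posts deleted, and let K be the adjacency matrix of G, with rows indexed by black vertices and columns by white ones.

For a function f on the lattice points of P, write f(T) and f(s) for its sums over a triangle T and over a step s.

**Lemma 1.** *The matrix K is square. If f is real and vanishes at the posts, then for every real λ*

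$$\lambda^2+\sum_{T\ \rm up}(f(T)-\lambda)^2=\sum_{T\ \rm down}(f(T)-\lambda)^2+\sum_{s}(f(s)-\lambda)^2 . \tag{2.2}$$

An interior point or edge of P lies in equally many up and down triangles. A boundary point or edge lies in one more up triangle than down triangles. Let L be the perimeter, S = L/3 + 1 the number of steps, and U, D the numbers of up and down triangles. Counting edges gives U − D = L/3 = S − 1, which matches the coefficients of λ².

The terms linear in λ match because Σ_up f(T) − Σ_down f(T) is the sum of f over the boundary. Likewise

$$\sum_{\rm up} f(T)^2-\sum_{\rm down} f(T)^2=\sum_{w\in\partial P}f(w)^2+2\sum_{ww'\subset\partial P}f(w)f(w')=\sum_s f(s)^2 ,$$

since a step carries at most two nonzero values, at adjacent points. This proves (2.2).

Finally, if P has I interior lattice points, then U + D = 2I + L − 2. Hence U = I + L − S, the number of white vertices of G. □

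If w is a corner of a down triangle T of P, let w^T be the mirror image of w in the opposite side. It lies in P and has the same type as w.

**Lemma 2.** *The matrix K is invertible. Define*

$$H(w)=\sum_b K^{-1}(w,b)$$

*on the white vertices of G, and H = 0 at the posts. Then:*

*(i) Σ_s (H(s) − 1)² ≤ 1;*

*(ii) for each down triangle T, the difference H(w^T) − H(w) is the same for its three corners w;*

*(iii) at an interior point w, H(w) is the average of H(w^T) over the three down triangles containing w.*

Suppose Kf = 0, and extend f by zero to the posts. Then f(T) = 0 on up triangles, and (2.2) with λ = 0 gives f(T) = 0 on down triangles too. Two triangles sharing an edge therefore have equal values at their opposite corners. It follows that f(w) depends only on the type of w. There are posts of every type, so f = 0.

By definition H(T) = 1 on every up triangle. Taking λ = 1 in (2.2) gives (i). Comparing a down triangle T with an adjacent up triangle gives

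$$H(w^T)-H(w)=1-H(T),$$

which proves (ii). At an interior point w, the sum of H(T) over the three down triangles equals the sum over the three up triangles, which is 3. This gives (iii). □

A cycle of G encloses only hexagonal faces, since the posts lie on ∂P. By Kasteleyn's theorem [17], all perfect matchings of G have the same sign in det K. Their number is |det K|, which is positive by Lemma 2.

## 3. Fully packed loops on the honeycomb lattice

### 3.1. Model and crossing probabilities

Choose a perfect matching of G uniformly at random, and call all other edges of Γ *occupied*. This is the uniform FPL model on G, with every edge leaving G occupied.

Where several edges meet at a post, we pull their ends slightly apart along ∂P. These ends are called *terminals*. So are the boundary lattice points other than posts: each has two edges in Γ, exactly one of which is occupied. The occupied edges form disjoint loops and paths, and the paths pair the terminals.

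The terminals cut ∂P into an even number of intervals, to which we give alternating signs once and for all. The loops and paths cut P into regions. These inherit signs, opposite on the two sides of each curve. The regions are the spin clusters of the triangular Ising antiferromagnet at zero temperature.

For x ∈ A_j and ε = ±, define

$$p^\varepsilon(x)=\operatorname{Prob}\big(\text{some region of sign }\varepsilon\text{ meets both arcs }(a_{j+1},x)\text{ and }(a_{j+2},a_j)\big).$$

All arcs are counterclockwise. Each function p^ε is nondecreasing along A_j.

### 3.2. Two topological lemmas

Fix a lattice point u ∈ A_j that is not a post. Let ε(u) be the sign of the interval just before u.

The three marked points and the terminals other than u are even in number. They cut ∂P into segments. We *close* a configuration by adjoining every second segment, choosing the family that does not contain u. The result consists of loops and two disjoint paths, which pair the four points u, a₀, a₁, a₂.

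**Lemma 3.** *After closing, u is paired with a_{j+2} exactly when the event defining p^{ε(u)}(u) occurs. Otherwise it is paired with a_{j+1}.*

Write ε = ε(u) and travel along ∂P. At a terminal other than u, both the sign and the property of being adjoined change. At u only the sign changes, and at a marked point only the property changes. So the part of the boundary that is not adjoined has sign ε on (a_{j+1}, u) and (a_{j+2}, a_j). It has sign −ε on the other two arcs.

Push the adjoined segments slightly into P, and reverse the sign of the thin strips behind them. The four arcs now have constant, alternating signs, and the two paths are the interfaces between them. The only new connections are between regions that already met the same arc and had its sign. Thus the two arcs of sign ε lie in one region exactly when the original crossing occurs. In that case the paths go round the two arcs of sign −ε, and one of them joins u to a_{j+2}. In the other case u is joined to a_{j+1}. □

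**Lemma 4.** *Consider a finite graph embedded in a closed disc. Suppose that three boundary points a₀, a₁, a₂, in counterclockwise order, have degree one, an interior point b has degree three, and all other vertices have degree two. For an edge e at b, detach e from b and follow the path that starts along e. Let a_{ℓ(e)} be its endpoint.*

*(i) If the three edges at b carry types c(e) that decrease by one counterclockwise, then exactly one of them satisfies ℓ(e) = c(e).*

*(ii) If the path starting along e meets the arc (a_{j+1}, a_{j+2}), then ℓ(e) ≠ j.*

There are two possibilities. In the first, two of the branches at b form a loop and the third leads to a marked point. Then ℓ is the same for all three edges, and (i) holds.

In the second, the three branches lead disjointly to the three marked points. By planarity ℓ increases by one counterclockwise. Then ℓ − c increases by two from each edge to the next, so it vanishes exactly once mod 3.

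For (ii), after detaching e the two other marked points are joined by a path disjoint from the one starting along e. This is impossible if the latter joins a point of (a_{j+1}, a_{j+2}) to a_j. □

### 3.3. The sum rule

**Theorem 1.** *Let u ∈ A_j be a lattice point that is not a post. Then*

$$p^{\varepsilon(u)}(u)=\begin{cases}H(u)&\text{if } c(u)=j+2,\\[2pt] 1-H(u)&\text{if } c(u)=j+1,\end{cases}\qquad H(u)=\sum_b K^{-1}(u,b). \tag{3.1}$$

By Lemma 3 it suffices to show that H(u) is the probability that u is paired with a_{c(u)}.

A *defect state* is a pair (b, M), where b is a black vertex and M is a perfect matching of G − u − b. Its sign is that of the bijection from white to black vertices which agrees with M and sends u to b. Replace column u of K by a column of ones and apply Cramer's rule. This gives

$$H(u)\det K=\sum_{(b,M)}\operatorname{sgn}(b,M). \tag{3.2}$$

In a defect state, occupy the edges of Γ outside M, and adjoin the same boundary segments as in Section 3.2. Both edges at u are now occupied, so u has degree two. The vertex b has degree three, the marked points have degree one, and all other vertices have degree two.

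Give each edge bw the type c(w). These types decrease counterclockwise around b. By Lemma 4(i), there is exactly one neighbour w of b such that the path starting along bw ends at a_{c(w)}. Call it the *good neighbour*. By (2.1) and Lemma 4(ii), it is not a post.

Suppose the good neighbour w is not u. Then M matches w to some black vertex b′ ≠ b. Set

$$M'=M-wb'+wb .$$

Compare the curves of (b, M), with bw detached from b, to those of (b′, M′), with b′w detached from b′. In both pictures the two edges at b not leading to w are occupied and joined, and the same holds at b′. The only difference is that the path through w begins with bw in one picture and with b′w in the other. Its endpoint is therefore the same, and w is also the good neighbour in (b′, M′).

So (b, M) ↦ (b′, M′) is an involution on the states whose good neighbour is not u. It exchanges the images of u and w under the bijection, and hence reverses the sign. These states cancel in (3.2).

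In the remaining states b is adjacent to u, and M + ub is a perfect matching of G. The path starting along bu continues as the path issuing from the terminal u in that matching. These states thus correspond bijectively to the FPL configurations in which u is paired with a_{c(u)}. Each has the sign of det K. Dividing (3.2) by det K proves the theorem. □

### 3.4. Application: Cardy's formula

Let Ω be a bounded Jordan domain with three boundary points a₀, a₁, a₂ in counterclockwise order. Let Φ be the conformal map from Ω onto the equilateral triangle with Φ(a_j) = τ^j. It extends continuously to the boundary.

Let P_n be step polygons on the lattices δ_n𝕋, with δ_n → 0. We say that they *converge to Ω* if there are homeomorphisms ∂Ω → ∂P_n that respect the marked points and tend uniformly to the identity.

Every such Ω can be approximated in this way. First approximate ∂Ω by a simple polygon having a small horizontal, rightward segment near each a_j. On a fine lattice, place a short step along each of these segments. Arrange that each short step ends in the coset of 3δ𝕋 where the next one begins; this is consistent because the three steps add up to 6δ. Extend them by long steps along the horizontal segments. Then follow the rest of the polygon by long steps, erasing any small loops. This is possible because every direction is a nonnegative combination of two of 1, τ, τ².

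**Theorem 2.** *Suppose that P_n converges to Ω, and that x_n ∈ A_j(P_n) tends to x. Then, for either sign ε,*

$$\lim_{n\to\infty}p_n^{\varepsilon}(x_n)=\frac{|\Phi(x)-\Phi(a_{j+1})|}{|\Phi(a_{j+2})-\Phi(a_{j+1})|}. \tag{3.3}$$

This is Cardy's formula in Carleson's form. If Ω is mapped to the upper half-plane with a_{j+1}, x, a_{j+2}, a_j going to 0, η, 1, ∞, the right side equals

$$\frac{3\,\Gamma(2/3)}{\Gamma(1/3)^2}\;\eta^{1/3}\,{}_2F_1\!\left(\tfrac13,\tfrac23;\tfrac43;\eta\right).$$

The proof has four steps. Throughout, we identify ∂P_n with ∂Ω by the given homeomorphisms.

*Boundary values.* The functions p_n^± are monotone on each arc. By Helly's theorem, along a subsequence they converge pointwise to functions p^± that are monotone on each arc. Let E be the countable set consisting of the marked points and the discontinuities of p^±. For x ∉ E, monotonicity gives p_n^±(x_n) → p^±(x) whenever x_n → x.

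Let u, v be the two inner lattice points, in order, of a long step s on A_j. Their types are j+2 and j+1. They are consecutive terminals, so ε(v) = −ε(u). Theorem 1 gives

$$H_n(s)-1=p_n^{\varepsilon(u)}(u)-p_n^{-\varepsilon(u)}(v).$$

The number of long steps in any fixed boundary neighbourhood of x tends to infinity. By Lemma 2(i), we can therefore choose long steps s_n tending to x with H_n(s_n) → 1. Hence p⁺(x) = p⁻(x) for x ∉ E. Call this common value p(x).

On A_j ∖ E define

$$g_j=0,\qquad g_{j+1}=1-p,\qquad g_{j+2}=p .$$

By Theorem 1 and (2.1), 0 ≤ H_n ≤ 1 on the boundary. Moreover H_n(w_n) → g_k(x) whenever boundary lattice points w_n of type k tend to x ∉ E.

*Harmonicity.* Consider the random walk that jumps from w to one of the three points w^T with equal probabilities, stopped on ∂P_n. It stays in P_n and preserves the type. By Lemma 2(iii), H_n(w) is the expectation of H_n at the stopping point.

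The three jumps have equal length and make angles of 120°. So the walk has mean zero and isotropic covariance, and it converges to Brownian motion.

Brownian motion enters the exterior of Ω immediately after first hitting ∂Ω. Indeed, it then makes arbitrarily small loops around the hitting point, and each such loop meets the connected exterior of the Jordan curve. It follows that the stopping point of the walk converges in law to harmonic measure, which does not charge E.

Thus H_n, restricted to points of type k, converges locally uniformly in Ω to the bounded harmonic function h_k with boundary values g_k. This function is continuous up to ∂Ω ∖ E.

*Holomorphicity.* Let d_k = τ^k d₀, for k = 0, 1, 2, be the unit vectors pointing from the corners of a down triangle to its centre. The corresponding corners have types k + r, where r depends on the triangle. At the corner numbered k we have w^T = w + √3 δ_n d_k.

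Fix r and a smooth test function φ with compact support in Ω. Multiply the differences in Lemma 2(ii) by δ_n φ(centre of T), sum over the triangles with this r, and sum by parts. In the limit, ∫ h_{k+r} ∂_{d_k}φ is independent of k. Hence so is ∂_{d_k} h_{k+r}.

Write v_j = ∂_x h_j + i∂_y h_j. We have shown that

$$\operatorname{Re}(\bar d_{k+1}v_{j+1})=\operatorname{Re}(\bar d_k v_j)\qquad\text{for all } j,k .$$

This means v_{j+1} = τv_j. The function F = h₀ + τh₁ + τ²h₂ therefore satisfies

$$2\bar\partial F=\sum_j\tau^jv_j=v_0\sum_j\tau^{2j}=0 .$$

*Identification.* On A_j ∖ E the bounded holomorphic function F has boundary value (1 − p)τ^{j+1} + pτ^{j+2}. This lies on the same side of the triangle as the value of Φ. Hence

$$F-\Phi\in i\tau^j\,\mathbb R\qquad\text{on } A_j\setminus E .$$

The bounded harmonic function Re (F − Φ)³ thus vanishes on ∂Ω ∖ E, and so vanishes identically. Consequently F − Φ is constant. The constant lies on all three lines iτ^jℝ, so it is zero.

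Therefore p equals the right side of (3.3) outside E. That expression is continuous and increases from 0 to 1 along A_j. Since the p_n^± are monotone with values in [0, 1], they converge to it uniformly on A_j. The limit does not depend on the subsequence, and the theorem follows. □

## 4. A sum rule on the square lattice

The argument of Theorem 1 also applies to the FPL model of the Razumov–Stroganov correspondence.

Take the grid of vertices (x, y) with 1 ≤ x ≤ m and 1 ≤ y ≤ n, where n is even. A vertex is even or odd according to the parity of x + y. Consider six-vertex configurations with alternating boundary arrows: at an even vertex, vertical external arrows point out and horizontal ones point in, and the reverse holds at an odd vertex.

An edge is occupied if its arrow enters an even vertex or leaves an odd one. This is the usual bijection with FPL configurations. The terminals are the ends of the external edges on the left and right sides.

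Let Z be the number of configurations, and let Z_× be the number having a path from the left side to the right side. Let u be the left external edge at (1,1), which is incoming. For an outgoing external edge z, let Z(z) be the number of six-vertex configurations when the arrows at both u and z are reversed.

**Theorem 3.** *With the sum taken over the outgoing external edges of the right side,*

$$Z_\times=\sum_{z}Z(z). \tag{4.1}$$

A *defect state* is now an arrow configuration with u reversed and the other boundary arrows unchanged, which obeys the ice rule except at one vertex v having three outgoing arrows. Give it the sign + or − according as v is even or odd. Let Σ be the sum of these signs. We compute Σ in two ways.

Choose an outgoing edge e at v and reverse the half of e adjacent to v. The result is a *split configuration*: the ice rule holds at every vertex, and the two halves of e point away from its midpoint. If e is internal, the split configuration comes from exactly two defect states, of opposite signs. If e is external, it comes from exactly one.

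*Types.* Give the bottom left outer face height 0, and let the height increase by one on crossing an arrow from its right to its left. Compute the height of any face by going east through the bottom outer faces and then north, crossing external edges at their outer ends. The type of a split configuration, mod 3, is

- the height of the face east of e, if e is vertical;
- the height of the face south of e, minus one, if e is horizontal.

In a defect state, let t be the height southeast of v. Let s_S and s_E be +1 or −1 according as the south and east edges at v are outgoing or incoming. The types associated with the south, east, north and west edges are

$$t,\qquad t-1,\qquad t+s_E,\qquad t-s_S-1 .$$

For each of the four positions of the incoming edge, the types of the three outgoing edges decrease by one counterclockwise.

Going counterclockwise from the bottom left corner, the original boundary heights are 0 before each outgoing arrow and 1 after it. An outgoing external edge therefore has type 1 on the bottom, 2 on the right and 0 on the top. On the left side, the reversal of u lowers the heights by 2, which gives type 1. The edge u itself has type 2.

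*First evaluation.* In each defect state, split the edge of type 2. Internal edges cancel in pairs. The edge u contributes +Z. The outgoing edges on the right are attached to odd vertices, so

$$\Sigma=Z-\sum_z Z(z). \tag{4.2}$$

*Second evaluation.* Put a₀, a₁, a₂ at the southeast, northeast and northwest corners of the rectangle. An outgoing external edge other than u on the arc (a_{j+1}, a_{j+2}) then has type j. Close the configurations as in Section 3.2. Since n is even, no part of the top or bottom side is adjoined.

In a split configuration, exactly one half of e is occupied. A path therefore starts at the midpoint of e and ends at some a_ℓ. Call the split configuration *good* if ℓ is its type.

Every defect state has exactly one good splitting. If v is odd, its three outgoing edges are the occupied ones, and splitting detaches one of them; Lemma 4(i) applies. If v is even, only its incoming edge is occupied, and splitting merely prolongs the path ending at v. Then ℓ is the same for the three choices, and exactly one has type ℓ.

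Good splittings at internal edges cancel in pairs. For an external edge other than u, the path either meets the boundary arc of that edge or can be prolonged to it along the unoccupied outer half. By the planarity argument of Lemma 4(ii), such a splitting is never good.

The splittings at u are the original configurations, and they are good when u is paired with a₂. As in Lemma 3, this happens exactly when the top and bottom sides lie in one region, that is, when no path joins the left side to the right side. Hence Σ = Z − Z_×. Comparison with (4.2) proves (4.1). □

## 5. Conclusion

On the honeycomb lattice, the agreement between fully packed loops and percolation holds for limiting crossing probabilities in every Jordan domain. On both lattices it is accompanied by an exact identity that removes the loop connectivities from the problem.

Three things are not proved here. First, the boundary conditions in Theorem 2 depend on three of the four marked points, and we do not treat other boundary conditions or the whole-plane measure of [10]. Second, we do not prove convergence of the curves to SLE₆ or CLE₆, because exploring a path does not leave a step polygon behind. Third, on the square lattice we have the identity (4.1) but not its limit. Cardy's formula there is now equivalent to an asymptotic statement about the six-vertex partition functions Z(z) alone.

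## Appendix A. Small cases

The smallest step polygon is the triangle of side 2, made of three short steps. The graph G is a single hexagon, and H = 1/2 at its three white vertices. Of the two FPL configurations, exactly one has the crossing in (3.1).

Next take the triangle with vertices 0, 5 and 5e^{iπ/3}, each side being a long step followed by a short one. Solving H(T) = 1 on the up triangles gives H(1) = 1/5, H(2) = 3/5 and H(4) = 4/5 on the bottom side. Direct enumeration gives 35 configurations. For u = 1, seven of them have the crossing in (3.1), as Theorem 1 predicts.

On the square lattice with m = 3 and n = 4 there are Z = 17 configurations, of which Z_× = 11 have a path from left to right. The two outgoing edges of the right side give Z(z) = 7 and 4, in agreement with (4.1).
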